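# The Sample Complexity of Nonconvex Stochastic Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many independent sample losses are needed to find a point where a nonconvex population loss has gradient norm at most $\varepsilon$? Variance reduction uses $O(\varepsilon^{-3})$ smooth losses, and SGD uses $O(\varepsilon^{-4})$ when only the population loss is smooth. These rates are known to be optimal in the number of gradient queries. For a learner that sees each loss in full and computes without limit, the best lower bound was the convex one, $\Omega(\varepsilon^{-2})$. We close this gap. Every learner needs $\widetilde\Omega(\varepsilon^{-3})$ samples, even when all losses are smooth and Lipschitz. A second construction gives the tight bounds $\Omega(\varepsilon^{-4})$, $\Omega(\varepsilon^{-3.5})$ and $\Omega(\varepsilon^{-3})$ for the three other standard classes.

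## 1. The problem and the results

An *instance* is a distribution over differentiable losses $f$ on a Euclidean space of any finite dimension. Its population loss $F=\mathbb E f$ satisfies
$$F(0)-\inf F\le\Delta,\qquad \mathbb E\|\nabla f(x)-\nabla F(x)\|^2\le\sigma^2\quad\text{for all }x .$$
A *learner* receives $n$ independent losses, each as a complete function, and outputs a point $\hat x$. It may randomize and has unlimited computation. It *succeeds* if $\|\nabla F(\hat x)\|\le\varepsilon$. This is the statistical learning, or global oracle, model of [11].

A function is *$L$-smooth* if its gradient is $L$-Lipschitz. An instance is *mean-square $L$-smooth* if $\mathbb E\|\nabla f(x)-\nabla f(y)\|^2\le L^2\|x-y\|^2$ for all $x,y$.

### Previous results

Allen-Zhu [1] asked how much an online method can improve on the $\varepsilon^{-4}$ rate of SGD, and obtained $\widetilde O(\varepsilon^{-3.25})$. The best upper bounds now known are in the table below.

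Arjevani et al. [3, 4] proved matching lower bounds on the number of *oracle queries*. Recent work gives tight query bounds for individually smooth finite sums [17] and for second-order stationarity [19]. Such results do not bound the amount of data needed, because a learner can query each sample arbitrarily often.

For convex losses, Foster et al. [11] showed that the sample complexity is $\widetilde\Theta(\sigma^2/\varepsilon^2)$, which can be far below the query complexity. Arora et al. [5] note that no better sample lower bound is known for nonconvex losses. I know of no later improvement.

| Assumption | Upper bound | Previous sample lower bound | This paper |
|---|---|---|---|
| Every $f$ smooth and Lipschitz | $\varepsilon^{-3}$ [9, 20] | $\varepsilon^{-2}$ | $\widetilde\Omega(\varepsilon^{-3})$ |
| Mean-square smooth, with or without Lipschitz $\nabla^2F$ | $\varepsilon^{-3}$ [9, 20] | $\varepsilon^{-2}$ | $\Omega(\varepsilon^{-3})$ |
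| $F$ smooth, $\nabla^2F$ Lipschitz | $\varepsilon^{-3.5}$ [7, 10] | $\varepsilon^{-2}$ | $\Omega(\varepsilon^{-3.5})$ |
| $F$ smooth | $\varepsilon^{-4}$ [12] | $\varepsilon^{-2}$ | $\Omega(\varepsilon^{-4})$ |

### New results

In both theorems, $C$ is a sufficiently large absolute constant.

**Theorem 1 (smooth losses).** Put $\Lambda=\min\{L_1,L\varepsilon/\sigma\}$ and
$$n_*=\frac{\Delta\Lambda\sigma^2}{\varepsilon^4}=\min\Big\{\frac{\Delta L_1\sigma^2}{\varepsilon^4},\frac{\Delta L\sigma}{\varepsilon^3}\Big\},\qquad K=C\log^C(3+n_*).$$
Suppose $\sigma\ge K\varepsilon$ and $\Delta\Lambda\ge K\varepsilon^2$. Every learner with $n\le n_*/K$ samples succeeds with probability at most $1/4$ on some instance in which $F$ is $L_1$-smooth and every loss is $L$-smooth and $(\sigma+\sqrt{\Delta\Lambda})$-Lipschitz.

**Theorem 2 (Lipschitz Hessian, no logarithms).** Put $\Lambda=\min\{L_1,L\varepsilon/\sigma,\sqrt{L_2\varepsilon}\}$ and $n_*=\Delta\Lambda\sigma^2/\varepsilon^4$. Suppose $\sigma\ge C\varepsilon$ and $\Delta\Lambda\ge C\varepsilon^2$. Every learner with $n\le n_*/C$ samples succeeds with probability at most $1/4$ on some mean-square $L$-smooth instance in which $F$ is $L_1$-smooth and $\nabla^2F$ is $L_2$-Lipschitz.

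The values $L=\infty$ and $L_2=\infty$ are allowed, which gives the last two rows of the table. Three consequences follow.

* The dimension-free minimax rate for the population gradient norm of smooth Lipschitz losses is $\widetilde\Theta(n^{-1/3})$. Multiple passes, higher derivatives and exact empirical risk minimization cannot improve it.
* Suppose the losses are smooth and $F$ has $\mu$-bounded nonconvexity, as in assumptions (A1)–(A3) of [1]. For fixed $\Delta,L,\sigma$, the sample complexity is $\widetilde\Theta(\varepsilon^{-2}+\min\{\mu\varepsilon^{-4},\varepsilon^{-3}\})$. The lower bound is Theorem 1 with $L_1=\mu$, together with [11]. The upper bounds are in [2, 9].
* The lower bounds also apply to finding approximate local minima.

**Limitations.** The hard instances have dimension at least exponential in $1/\varepsilon$, so the theorems concern dimension-free guarantees. I do not obtain individual smoothness and a Lipschitz Hessian in the same instance.

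### Ideas and credit

For Theorem 1, Section 3 builds a game on a tree in which each round makes the samples used in it useless for later rounds. This is the idea of interactive fingerprinting [14, 18]. Those attacks rely on an adversary who secretly knows the distribution, an issue studied in [8, 16]. Here the learner can read the whole attack, so each sample must detect by itself that it has been used. Sections 4 and 5 turn the game into smooth losses, all of whose population stationary points encode a win.

For Theorem 2, each stage doubles the precision to which a hidden vector must be known. The geometry resembles the hyperbolic lower bound of [13].

Both proofs borrow the chain structure of [6]. The rescaling, and the idea of confining the noise to one stage, come from [3].

## 2. Conventions and rescaling

Constants in $O(\cdot)$ are absolute unless subscripted. In particular, they never depend on a dimension. Fix a $C^\infty$ nonincreasing function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
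$$N(x)=\sqrt{1+\|x\|^2},\qquad \kappa(x)=\nabla N(x)=x/N(x).$$
The map $\kappa$ and its first two derivatives are $O(1)$. We also use the standard fact that a nonnegative $O(1)$-smooth function $a$ satisfies $\|\nabla a\|^2=O(a)$.

Let $T\ge2$ be even and let $s\ge2$ be an integer. Call a random instance *$(T,s,Q)$-hard* if:

* it always has gap at most $QT$, variance at most $(Qs)^2$, and $Q$-smooth $F$;
* every learner with $n<Ts^2/8$ samples achieves $\|\nabla F(\hat x)\|\le1/Q$ with probability at most $1/4$.

**Proposition A.** There is a $(T,s,Q)$-hard instance with $Q=(\log Ts)^{O(1)}$ whose losses are all $Qs$-smooth and $Q(s+\sqrt T)$-Lipschitz.

**Proposition B.** There is a $(T,s,Q)$-hard instance with $Q=O(1)$ that is mean-square $Qs$-smooth and has $Q$-Lipschitz $\nabla^2F$.

*Proof of the theorems.* Both propositions remain true if $Q$ is increased. Take $Q=(\log(3+n_*))^{O(1)}$ for Theorem 1 and $Q=O(1)$ for Theorem 2. Set
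$$s=\Big\lfloor\frac{\sigma}{\varepsilon Q^2}\Big\rfloor,\qquad T=2\Big\lfloor\frac{\Delta\Lambda}{2\varepsilon^2Q^4}\Big\rfloor,\qquad R=\frac{\varepsilon Q^2}{\Lambda}.$$
The hypotheses give $s,T\ge2$, $Ts\le n_*$ and $Ts^2/8\ge n_*/(64Q^8)$.

Replace each loss $f$ by $\varepsilon QR\,f(\cdot/R)$. Accuracy $1/Q$ becomes $\varepsilon$, the gap is at most $\Delta$, and the variance is at most $\sigma^2$. The population loss is $\Lambda$-smooth. The individual or mean-square smoothness is $\Lambda s\le L$.

In Theorem 1 the Lipschitz constant is $\varepsilon Q^2(s+\sqrt T)\le\sigma+\sqrt{\Delta\Lambda}$. In Theorem 2 the Hessian has Lipschitz constant $\Lambda^2/(\varepsilon Q^2)\le L_2$. Averaging over the random instance gives a fixed hard instance for each learner. ∎

## 3. A game that uses up samples

Let $C_0$ be a large absolute integer, chosen last. Put
$$\tau=\frac1{20T^2},\qquad M=(C_0Ts)^{10},\qquad d=2M+1,\qquad \eta=\frac{s\sqrt T}{\tau\sqrt M}.$$
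Let $\ell$ be the least integer with $m:=2^{\ell-1}\ge10^7d$. Then
$$\ell=O(\log(C_0Ts)),\qquad \sqrt T\,\eta\le (C_0Ts)^{-1}.\tag{1}$$

**The tree.** Index the coordinates of $\mathbb R^d$ by $-M,\dots,M$, and let $\Sigma=\{-M,\dots,M\}\times\{+,-\}$. A string $c\in\Sigma^m$ with empirical distribution $\hat c$ encodes the vector
$$a(c)_j=\sqrt{\hat c(j,+)}-\sqrt{\hat c(j,-)},\qquad\|a(c)\|\le1 .$$
It also encodes the integer $j(c)$, the first index maximizing $|a(c)_j|$. The nodes of depth $t\le T$ are $V_t=(\Sigma^m)^t$. We write $|v|$ for the depth of $v$.

**The secrets.** For each node $w$ of even depth less than $T$, independently draw a uniformly random orthonormal system $\theta_w,\xi_{w,1},\dots,\xi_{w,M}$ in $\mathbb R^d$. Put
$$z_{w,0}=\theta_w,\qquad z_{w,i}=\theta_w+s\,\xi_{w,i}\quad(1\le i\le M).$$
The indices $1,\dots,M$ form the population, and $\mathbb E_i$ averages over them. Index $0$ is a noiseless reference.

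**The tables.** A round consists of two moves. The first names a vector correlated with $\theta_w$, and the second reports that correlation. Define the discrepancy seen by index $i\ge0$ by $D_i(\text{root})=0$ and, for $w$ of even depth,
$$D_i(w,c)=\max\Big\{D_i(w),\ \frac{3/4-|\langle z_{w,i},a(c)\rangle|}{\tau}\Big\},$$
$$D_i(w,c,c')=\max\Big\{D_i(w,c),\ \Big|\frac{\langle z_{w,i},a(c)\rangle}{\tau}-j(c')\Big|\Big\}.$$
The *rejection score* is $r_i(v)=\min\{1,(D_i(v)-|v|)_+\}$.

Define $h:\mathbb R\to\mathbb R^d$ by $h(u)_j=(1-|u-j|)_+$. It is $\sqrt2$-Lipschitz. The *hint* at an internal node $v$ is $q_i(v)=(1-r_i(v))\,p_i(v)$, where
$$p_i(w)=z_{w,i},\qquad p_i(w,c)=h\big(\langle z_{w,i},a(c)\rangle/\tau\big).$$
Note that $\|q_i(v)\|\le2s$ and $1/\sqrt2\le\|p_0(v)\|\le1$. The *table* of $i$ lists $r_i$ and $q_i$ on the whole tree.

**Lemma 3.**

(a) At every node, $\mathbb E_i(r_i-r_0)^2\le\eta^2$. At every internal node, $\|\mathbb E_iq_i-q_0\|\le3\eta$.

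(b) If $r_0(v)<1$ and $a(c)$ is within $1/4$ of $\pm p_0(v)/\|p_0(v)\|$, then $r_0(v,c)=0$.

*Proof.* (a) The difference $|D_i-D_0|$ is at most the largest of the numbers $s|\langle\xi_{w,i},a(c)\rangle|/\tau$ along the path. By Bessel's inequality, each has mean square at most $s^2/(\tau^2M)$. This proves the first bound.

At odd depth, the second bound follows from $\|q_i-q_0\|\le\|p_i-p_0\|+|r_i-r_0|$. At even depth,
$$\mathbb E_iq_i-q_0=\mathbb E_i(r_0-r_i)\theta_w+s\,\mathbb E_i(1-r_i)\xi_{w,i},$$
which has norm at most $\eta+s/\sqrt M$ by orthonormality.

(b) We have $D_0(v)<|v|+1$, so it suffices to show that the new term in $D_0(v,c)$ is at most $1$.

If $|v|$ is even, then $|\langle\theta_v,a(c)\rangle|\ge3/4$, as required. If $|v|$ is odd, write $p_0(v)=h(u)$. Its normalization has an entry at least $1/\sqrt2$. So $|a(c)_j|>0.45$ for some $j$, while $|a(c)_j|\le1/4$ off the support of $h(u)$. Hence $|u-j(c)|<1$. ∎

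**Lemma 4.** Fix $S\subseteq\{1,\dots,M\}$ with $|S|=n<Ts^2/8$. Given the tables of all $i\in S$, any procedure outputs a leaf with $r_0<1$ with probability at most $1/40$.

*Proof.* For $w$ of even depth, let $S_w=\{i\in S:D_i(w)<T+1\}$. These sets shrink along each path. In order of increasing depth, reveal the vectors $z_{w,i}$ with $i\in S_w$. Each $S_w$ is determined by the vectors revealed at its ancestors.

If $i\notin S_w$, then $r_i=1$ and $q_i=0$ on the whole subtree of $w$. So the revealed vectors determine the tables, and we may give them to the procedure.

The systems at different nodes are independent. Given everything revealed, the system at $w$ is therefore conditioned only on $(z_{w,i})_{i\in S_w}$. These vectors have Gram matrix $\mathbf 1\mathbf 1^\top+s^2I$, and each has inner product $1$ with $\theta_w$. The projection of $\theta_w$ onto their span is thus
$$\bar\theta_w=\frac{1}{|S_w|+s^2}\sum_{i\in S_w}z_{w,i}.$$
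The conditional law of $\theta_w-\bar\theta_w$ is rotation invariant in the orthogonal complement. By Chebyshev's inequality, except with probability $T/(2\tau^2(d-n))\le1/40$, every round $(w,c,c')$ on the output path satisfies
$$|\langle\theta_w-\bar\theta_w,a(c)\rangle|\le\tau.\tag{2}$$

Suppose (2) holds and the output leaf has $r_0<1$, so that $D_0<T+1$ along the path. Fix a round. Put $a=\pm a(c)$, with the sign chosen so that $u=\langle\theta_w,a\rangle\ge0$. Then $u\ge3/4-(T+1)\tau$.

Let $e_i=\langle z_{w,i},a\rangle-u=s\langle\xi_{w,i},a\rangle$. By (2),
$$\sum_{i\in S_w}e_i=(|S_w|+s^2)\langle\bar\theta_w,a\rangle-|S_w|u\ \ge\ s^2u-(n+s^2)\tau .$$
If $i\in S_{(w,c,c')}$, then both $\langle z_{w,i},a(c)\rangle$ and $\langle\theta_w,a(c)\rangle$ are within $(T+1)\tau$ of $\tau j(c')$. Hence $|e_i|\le2(T+1)\tau$. The set $X=S_w\setminus S_{(w,c,c')}$ therefore satisfies
$$\sum_{i\in X}e_i\ \ge\ s^2u-(n+s^2)\tau-2n(T+1)\tau\ \ge\ s^2/2 .$$
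Bessel's inequality gives $\sum_ie_i^2\le s^2$, so $|X|\ge s^2/4$ by Cauchy–Schwarz. The sets $X$ of the $T/2$ rounds are disjoint. Thus $n\ge Ts^2/8$, a contradiction. ∎

## 4. Enforcing a computation by stationarity

### 4.1 From hints to children

Fix $t\in\{1,\dots,T\}$. The vectors below consist of blocks indexed by $v\in V_{t-1}$. Define
$$\Phi_1:(\mathbb R^d)^{V_{t-1}}\to\mathbb R^{V_{t-1}\times\Sigma},\qquad\Phi_1(y)=\frac{(y_+,y_-)}{\max\{\|y\|,1/25\}},$$
where $y_\pm$ are the positive and negative parts of $y$.

For $2\le j\le\ell$, the map $\Phi_j$ first projects onto the ball of radius $2$. It then replaces each block $x$ by $|x|\otimes|x|/\|x\|$, with entrywise absolute values and $0\mapsto0$. The block map preserves norms and is $3$-Lipschitz.

Thus every $\Phi_j$ is $25$-Lipschitz and bounded by $2$. The map $\Phi_\ell$ takes values in $\mathbb R^{V_{t-1}\times\Sigma^m}=\mathbb R^{V_t}$. Let $G=\{v\in V_t:r_0(v)=0\}$.

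**Lemma 5.** Suppose $\|Y\|\ge1/25$, each block $Y_v$ is a scalar multiple of $q_0(v)$, and
$$\|y_1-\Phi_1(Y)\|+\sum_{j=2}^\ell\|y_j-\Phi_j(y_{j-1})\|\le10^{-4}.$$
Then $\|y_\ell\|\le1.1$ and $\|(y_\ell)_+|_G\|\ge0.9$.

*Proof.* By induction, all the vectors $y_j$ have norm within $10^{-4}$ of $1$. So the projections have no effect.

A nonzero block $x\in\mathbb R^{\Sigma^k}$ defines a probability law $x^2/\|x\|^2$ on strings. If $Y_v\neq0$, let $b_v=Y_v/\|Y_v\|$, and let $\mu_v=((b_v)_+^2,(b_v)_-^2)$ be the corresponding law on $\Sigma$. Let $W_v(x)$ be the least expected fraction of differing positions in a coupling of the law of $x$ with $\mu_v^{\otimes k}$. If $Y_v=0$, put $W_v\equiv1$. Define
$$W(y)=\sum_v\|y_v\|^2W_v(y_v).$$
Then $W(\Phi_1(Y))=0$. The block map does not increase $W$, since we can take two independent copies of an optimal coupling.

For blocks with $\|x\|\ge\|x'\|>0$, the total variation distance between their laws is at most
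$$\Big\|\frac x{\|x\|}-\frac{x'}{\|x'\|}\Big\|\le\frac{2\|x-x'\|}{\|x\|}.$$
So their contributions to $W$ differ by at most $4\|x\|\|x-x'\|$, and this also holds when $x'=0$. By Cauchy–Schwarz, $W$ is $16$-Lipschitz on the ball of radius $2$. The nonnegative vector $u=\Phi_\ell(y_{\ell-1})$ therefore has $W(u)\le16\cdot10^{-4}$.

Suppose $Y_v\neq0$, and draw $c$ from the law of $u_v$. The empirical distribution of $m$ independent draws from $\mu_v$ has expected $\ell_1$ error at most $\sqrt{2d/m}$. Hence
$$\mathbb E\|a(c)-b_v\|^2\le2\,\mathbb E\|\hat c-\mu_v\|_1\le4W_v(u_v)+2\sqrt{2d/m}.$$
Here $r_0(v)<1$ and $b_v=\pm p_0(v)/\|p_0(v)\|$. Lemma 3(b) and Markov's inequality give
$$\Pr[(v,c)\notin G]\le64W_v(u_v)+32\sqrt{2d/m}.$$
This bound is trivial when $Y_v=0$. Summing with weights $\|u_v\|^2$ gives $\|u|_{G^c}\|^2\le0.12$. So $\|u|_G\|\ge0.93$, and the claim follows from $\|y_\ell-u\|\le10^{-4}$. ∎

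### 4.2 Smooth links

Put $\delta=10^{-5}/\ell$. The next lemma uses Lasry–Lions regularization [15].

**Lemma 6.** For any $25$-Lipschitz map $\Phi$ there is a $26$-Lipschitz, $O(1/\delta)$-smooth function $g(y,y')$ such that
$$\big|\,g-\|y'-\Phi(y)\|\,\big|\le\delta/100,\qquad\text{and}\qquad g\ge\delta\ \Longrightarrow\ \|\nabla_{y'}g\|\ge1/2 .$$

*Proof.* Write $p=(y,y')$ and $\rho(p)=\|y'-\Phi(y)\|$. With $k=26$ and $\lambda=\delta/(100k^2)$, define
$$\rho_1(p)=\min_b\Big[\rho(p+b)+\frac{\|b\|^2}{4\lambda}\Big],\qquad g(p)=\max_a\Big[\rho_1(p+a)-\frac{\|a\|^2}{2\lambda}\Big].$$
All three functions are $k$-Lipschitz. The extrema are attained with $\|b\|\le4k\lambda$ and $\|a\|\le2k\lambda$, and $|g-\rho|\le k^2\lambda$.

The function $g+\|\cdot\|^2/(2\lambda)$ is a supremum of affine functions, so it is convex. Likewise $\rho_1-\|\cdot\|^2/(4\lambda)$ is concave. Therefore
$$g(p)-\frac{\|p\|^2}{2\lambda}=\max_q\Big[\rho_1(q)-\frac{\|q\|^2}{4\lambda}-\frac{\|q-2p\|^2}{4\lambda}\Big]$$
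is concave, being a partial maximum of a jointly concave function. Hence $g$ is $(1/\lambda)$-smooth.

If $g(p)\ge\delta$, the vector $y'-\Phi(y)$ has length at least $0.99\delta$ at $p$. It changes by at most $0.07\delta$ within distance $7k\lambda$ of $p$. Moving $y'$ opposite to its direction at $p$ therefore decreases $\rho$ at rate at least $1/2$ throughout that ball. The max–min formula, restricted to the stated ranges of $a$ and $b$, transfers this decrease to $g$ at $p$. ∎

### 4.3 Clocks

A clock is a periodic potential in one scalar variable. It can be stationary only at a position that reports a first failed test, or reports that all tests passed.

Let $\pi\in[0,1]^k$ be test scores, and put $\pi_{k+1}=0$. The weights
$$\omega_j=\pi_1\cdots\pi_{j-1}(1-\pi_j),\qquad 1\le j\le k+1,$$
sum to $1$. *Station $j$* is the interval $[j-0.6,\,j-0.4]$ modulo $k+1$. For $0\le\beta\le k+1$, define
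$$\mathcal C_k(\beta,\pi)=-\beta+(k+1)\sum_{j=1}^{k+1}\omega_j\big[1-\chi(5(\beta-j+0.6))\big].$$
This extends to a $C^\infty$ function of period $k+1$ in $\beta$. The formula gives two properties.

* **(C1)** $\partial_\beta\mathcal C_k=-1$ unless $\beta$ lies in a station $j$ with $\omega_j>0$.
* **(C2)** In station $j\le k$, the clock does not depend on $\pi_{j+1},\dots,\pi_k$, and it is nonincreasing in $\pi_j$.

Fix $C^\infty$ periodic gates $\gamma_j(\beta)\in[0,1]$ with $O(1)$ first and second derivatives. Gate $j$ equals $1$ on station $j$ and is supported in $(j-0.9,j-0.1)$ modulo $k+1$.

Let $g_j=g_j(y_{j-1},y_j)$ be the link of Lemma 6 for $\Phi_j$, and put $\pi_j=\chi(g_j/\delta-1)$. With $H=1+4\max|\gamma_j'|$, define
$$P(\beta,y_0,\dots,y_\ell)=H\,\mathcal C_\ell(\beta,\pi)+\sum_{j=1}^\ell\Big[N(y_j)+\gamma_j(\beta)\big(g_j-N(y_j)\big)\Big].$$
We have $|g_j-N(y_j)|\le4$. By the product rule, $P$ is $\ell^{O(1)}$-Lipschitz and $\ell^{O(1)}$-smooth. Also $P(0)-\inf P=O(\ell)$. The function $P$ does not depend on the secrets.

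**Lemma 7.** If $|\partial_\beta P|<1$ and $\|\nabla_{y_j}P\|<1/2$ for all $1\le j\le\ell$, then $\|y_j-\Phi_j(y_{j-1})\|\le3\delta$ for all $1\le j\le\ell$.

*Proof.* The gates have disjoint supports. By (C1) and the choice of $H$, the point $\beta$ lies in a station $j$ with $\omega_j>0$.

Suppose $j\le\ell$. Then $\pi_j<1$, so $g_j>\delta$. Gate $j$ equals $1$ and the other gates vanish. By (C2), $\nabla_{y_j}P=(1+\lambda)\nabla_{y_j}g_j$ for some $\lambda\ge0$. This has norm at least $1/2$ by Lemma 6, a contradiction.

So $j=\ell+1$. Then all the scores are positive, so all the links are less than $2\delta$. ∎

## 5. Proof of Proposition A

### 5.1 The losses

Stage $t\in\{1,\dots,T\}$ has a vector $x_t\in\mathbb R^{V_t}$ and a scalar $\alpha_t$. It also has the variables $\beta_t,y_{t,0},\dots,y_{t,\ell}$ of the potential $P_t$ constructed in Section 4. For $0\le i\le M$, define
$$J_i(x)=\frac{\sum_v(1-r_i(v))(x_v)_+^2}{N(x)^2},\qquad Y_i(x)=\big(\kappa(x)_v\,q_i(v)\big)_v .$$
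Thus $J_i$ measures the accepted mass of $x$, and $Y_i$ collects its hints. By convention, $Y_i(x_0)=q_i(\text{root})$.

Let $\psi(J)=1-\chi(10J-1)$. It vanishes for $J\le1/10$ and equals $1$ for $J\ge1/5$. Let $o_t=\gamma_1(\alpha_t)$, using the first gate of the clock $\mathcal C_1$. Define
$$\Gamma_t=o_t\,\chi\Big(\sum_{k<t}o_k\Big),\qquad U_i=\sum_{t=1}^T\Gamma_t\,\big\langle Y_i(x_{t-1}),\kappa(y_{t,0})\big\rangle .$$

**Lemma 8.** The function $U_i$ is linear in $q_i$. Its value, gradient and Hessian are $O(\max_v\|q_i(v)\|)$.

*Proof.* The map $Y_i$ is $\kappa$ followed by a linear operator of norm at most $\max_v\|q_i(v)\|$. So each inner product satisfies the stated bounds. It remains to show that, for every unit vector $e$,
$$\sum_t\big(|\Gamma_t|+|D\Gamma_t[e]|+|D^2\Gamma_t[e,e]|\big)=O(1).$$
Only the initial segment $I=\{t:\sum_{k<t}o_k<1\}$ contributes, and $\sum_{t\in I}o_t\le2$. Since $(o_t')^2=O(o_t)$, Cauchy–Schwarz gives $\sum_{t\in I}|o_t'e_t|=O(1)$. Also $\sum_t|o_t''|e_t^2=O(1)$. The product rule completes the proof. ∎

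Let $B=10^7(1+\max_t\operatorname{Lip}P_t)$. Let $A=1+C_UB$, where $C_U$ is an absolute bound on $\|\nabla U_0\|$. Both are $\ell^{O(1)}$. The losses are
$$f_i=\sum_{t=1}^T\Big[P_t+B\,N(y_{t,0})+\tfrac14N(x_t-y_{t,\ell})+A\,\mathcal C_1\big(\alpha_t,\psi(J_i(x_t))\big)\Big]-B\,U_i .$$
The instance is the uniform distribution on $f_1,\dots,f_M$. Each $f_i$ is determined by the table of $i$.

### 5.2 Regularity

The function $J_i$ takes values in $[0,1)$, and
$$\partial_vJ_i(x)=\frac{2c_vx_v}{N(x)^2},\qquad c_v=(1-r_i(v))\,\mathbf 1[x_v>0]-J_i(x).\tag{3}$$
Hence $\|\nabla J_i\|\le2/N(x)$. The numerator of $J_i$ is $2$-smooth and vanishes to second order at $0$, so the quotient rule shows that $J_i$ is $O(1)$-smooth. By Lemma 3(a) and (3), both $J_i(x)-J_0(x)$ and $\nabla J_i(x)-\nabla J_0(x)$ have root mean square $O(\eta)$ over $i$, uniformly in $x$.

The brackets in $f_i$ use disjoint variables. Each is $\ell^{O(1)}$-smooth and $\ell^{O(1)}$-Lipschitz, and its value at $0$ is within $\ell^{O(1)}$ of its infimum. Apply Lemma 8 to $q_i$, to $\mathbb E_iq_i$, and to $\mathbb E_iq_i-q_0$. We obtain:

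* Each $f_i$ is $\ell^{O(1)}s$-smooth and $\ell^{O(1)}(s+\sqrt T)$-Lipschitz.
* $F$ is $\ell^{O(1)}$-smooth and has gap at most $\ell^{O(1)}T$.
* The variance is at most $\mathbb E_i\|\nabla f_i-\nabla f_0\|^2=O((Bs+A\sqrt T\eta)^2)\le\ell^{O(1)}s^2$.

The same estimates give, at every point,
$$\|\nabla F-\nabla f_0\|\le\ell^{O(1)}\sqrt T\,\eta.\tag{4}$$

### 5.3 Stationary points encode a win

**Lemma 9.** There is an absolute $c>0$ such that $\|\nabla f_0\|\le\varepsilon_0:=c/A$ implies $J_0(x_T)>1/10$.

*Proof.* By (C1) and the choice of $A$, every stage is in one of two states.

* *Off:* $\alpha_t$ is in station $1$, and $J_0(x_t)<1/5$.
* *On:* $\alpha_t$ is in station $2$, and $J_0(x_t)>1/10$.

Suppose some stage is off, and let $t$ be the first. Then $\Gamma_t=1$, and $\Gamma_k=0$ for all $k\ne t$. We show that $J_0(x_t)>1/5$, which is a contradiction.

*Step 1: $y_{t,0}$ reads the hints.* Put $Y=Y_0(x_{t-1})$, so $\|Y\|\le1$. If $t=1$, then $\|Y\|=1$. Otherwise stage $t-1$ is on, and Cauchy–Schwarz gives
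$$\|Y\|^2\ge\tfrac12\sum_v\kappa(x_{t-1})_v^2(1-r_0(v))^2\ge\tfrac12J_0(x_{t-1})^2>\tfrac1{200}.$$
Write $y=y_{t,0}$. By the choice of $B$, the gradient $e$ of $N(y)-\langle Y,\kappa(y)\rangle$ has norm at most $10^{-7}$. Explicitly,
$$N(y)\,e=y-\big(I-\kappa(y)\kappa(y)^\top\big)Y=\mu y-Y,\qquad\mu=1+\frac{\langle y,Y\rangle}{N(y)^2}\in\big[\tfrac12,\tfrac32\big].$$
The first equality gives $\|y\|\le2$. The second then gives $\|y-Y/\mu\|\le10^{-6}$. Also $\|Y/\mu\|\ge1/25$.

*Step 2: the hints are turned into children.* The only term outside $P_t$ that involves $\beta_t,y_{t,1},\dots,y_{t,\ell}$ is $\frac14N(x_t-y_{t,\ell})$. Its gradient in $y_{t,\ell}$ has norm less than $1/4$. So Lemma 7 applies.

Since $3\delta\ell+25\cdot10^{-6}<10^{-4}$, Lemma 5 applies to $Y/\mu$. Thus $u=y_{t,\ell}$ satisfies $\|u\|\le1.1$ and $\|u_+|_G\|\ge0.9$.

*Step 3: $x_t$ has accepted mass.* Write $x=x_t$ and $J=J_0(x)$. Since only $\Gamma_t$ is nonzero, $U_0$ contributes nothing to the gradient in $x$. By (C2),
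$$\nabla_xf_0=\tfrac14\kappa(x-u)-\lambda'\nabla J_0(x),\qquad0\le\lambda'=O(A).$$
As $\|\nabla J_0\|\le2/N(x)$, this gradient can have norm at most $\varepsilon_0$ only if $\|x\|=O(A)$. Multiply by $4N(x-u)$ and use (3). For small $c$, we get some $\lambda\ge0$ and a vector $w$ with
$$(1-\lambda c_v)\,x_v=w_v\ \text{ for all }v,\qquad\|w-u\|\le0.1 .$$
In particular, $\|w\|\le1.2$ and $\|w_+|_G\|\ge0.8$.

If $c_v<0$, then $|x_v|\le|w_v|$ and $c_v\ge-J$. If $v\in G$ and $w_v>0$, then $x_v>0$, since otherwise the left side would be nonpositive. In that case $c_v=1-J$ and $x_v\ge w_v$.

The definition of $J$ gives $\sum_vc_vx_v^2=J$. Hence
$$J\ \ge\ (1-J)\|w_+|_G\|^2-J\|w\|^2\ \ge\ 0.64(1-J)-1.44J ,$$
and so $J\ge0.64/3.08>1/5$. ∎

By (1), we can choose $C_0$ so that the right side of (4) is at most $\varepsilon_0/2$.

Given a learner's output, draw a leaf $v$ with probability $\kappa(x_T)_v^2$, and assign the remaining probability arbitrarily. If $\|\nabla F(\hat x)\|\le\varepsilon_0/2$, then Lemma 9 shows that this leaf has $r_0(v)<1$ with probability greater than $1/10$.

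Condition on the sampled indices, which are independent of the secrets, and apply Lemma 4. This gives
$$\Pr\big[\|\nabla F(\hat x)\|\le\varepsilon_0/2\big]\le10/40 .$$
Since $2/\varepsilon_0=\ell^{O(1)}$, Proposition A follows. ∎

## 6. Proof of Proposition B

This section uses only the notation of Section 2. Let $\delta\in(0,1)$ be a small absolute constant, fixed in Lemma 12. The notation $o(1)$ refers to the limit $D\to\infty$ with $T$ and $s$ fixed.

### 6.1 Sketches

Let $E=(\mathbb R^D)^{\otimes k}$, where $k=(Ts^2)^2$ and $D$ is a multiple of $s^2$. The secret $\theta$ is uniform on the sphere of radius $\delta$ in $E$.

A sample chooses one tensor factor uniformly, together with a uniformly random projection of rank $D/s^2$ on that factor. Let $\Pi$ be the resulting projection on $E$. The sample's loss will depend only on $(\Pi,\Pi\theta)$. Put $Z=s^2\Pi-I$. Then
$$\mathbb EZ=0,\qquad\|Z\|\le s^2,\qquad\mathbb E\|Za\|^2\le s^2\|a\|^2\quad\text{for fixed }a.\tag{5}$$

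**Lemma 10.**

(a) For fixed $a,b\in E$, we have $\mathbb E\langle a,Zb\rangle^2\le2s^2\|a\|^2\|b\|^2/D$.

(b) For large $D$, no estimator based on $n<Ts^2/8$ independent pairs $(\Pi,\Pi\theta)$ is within $2^{-T}\delta$ of $\theta$ with probability greater than $1/4$.

*Proof.* (a) Condition on the factor. Then $\langle a,Zb\rangle=\operatorname{tr}(Z'R)$, where $R$ is a fixed $D\times D$ matrix with $\|R\|_F\le\|a\|\|b\|$. The matrix $Z'$ is symmetric and traceless, with $\|Z'\|_F^2=D(s^2-1)$.

The law of $Z'$ is invariant under orthogonal conjugation. So it is isotropic in the irreducible space of traceless symmetric matrices, which has dimension at least $D^2/2$. This gives the bound.

(b) Except with probability $n^2/(2k)\le1/128$, the samples use distinct factors. Their common kernel then has relative dimension $(1-s^{-2})^n\ge e^{-T/4}$.

Since $e^{-T/8}>2^{1-T}$, the component of $\theta$ in this kernel has norm at least $2^{1-T}\delta$ with probability $1-o(1)$. Given the projections and the complementary component, it is uniform on its sphere. A ball of half the radius contains an $o(1)$ fraction of that sphere. ∎

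### 6.2 Folding a large ball

Write $\mathbb B(R)$ for the ball of radius $R$ about $0$ in $E$.

**Lemma 11.** There are a finite-dimensional Euclidean space $\mathcal H$ and $C^\infty$ maps $\phi:E\to\mathcal H$ and $w:\mathcal H\to\mathbb B(2^{T+1})$ with these properties.

* On $\mathbb B(2^{T+2})$, we have $\|\phi\|\le1$, and the first four derivatives of $\phi$ are $O(1)$.
* $w(\phi(a))=a$ for all $a\in\mathbb B(2^T)$.
* The first three derivatives of $w$ are $O_T(1)$ everywhere. They are $O(1)$ within some absolute distance of $\phi(\mathbb B(2^T))$.

*Proof.* The Gaussian feature map $a\mapsto e^{-\|a\|^2/2}(a^{\otimes j}/\sqrt{j!})_{j\ge0}$ has kernel $e^{-\|a-b\|^2/2}$. Its $j$-th derivative along a unit vector has squared norm $(2j-1)!!$.

Its finite truncations converge in $C^4$ on $\mathbb B(2^{T+2})$. A long enough truncation $\phi$ therefore has the first property. On that ball it also satisfies
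$$\|\phi(a)-\phi(b)\|\ge\tfrac12\min\{1,\|a-b\|\}.$$

Let $\delta_0$ be a small absolute constant. Suppose $\|x-\phi(a_0)\|<\delta_0$ for some $a_0\in\mathbb B(2^{T+1})$. Every minimizer of $\frac12\|x-\phi(a)\|^2$ over $\mathbb B(2^{T+2})$ lies within $4\delta_0$ of $a_0$. On that small ball, the Hessian in $a$ is at least $(\frac14-O(\delta_0))I\succeq I/8$.

So the minimizer $w_0(x)$ is unique. By the implicit function theorem it is smooth, and its first three derivatives are $O(1)$. For such $x$, set
$$w(x)=w_0(x)\;\chi\big(8\delta_0^{-2}\|x-\phi(w_0(x))\|^2-1\big)\;\chi\big(\|w_0(x)\|^2-(2^T+1)^2\big),$$
and set $w=0$ elsewhere. The product of the cutoffs has compact support in the domain of $w_0$. It equals $1$ within an absolute distance of $\phi(\mathbb B(2^T))$. ∎

### 6.3 The ideal objective

The variables are $x_1,\dots,x_T\in\mathcal H$, and $x_0=\phi(0)$ is fixed. For $0\le t\le T$, put
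$$w_t=w(x_t),\qquad v_t=2^t\theta-w_t,\qquad u_t=\phi(2^t\theta),$$
$$e_t=\|x_t-\phi(w_t)\|^2+\|v_t\|^2,\qquad g_t=\phi(2w_t)+2D\phi(2w_t)v_t .$$
Note that $e_0=\delta^2$. Everywhere, the triangle inequality and Taylor's theorem give
$$\|x_t-u_t\|^2=O(e_t),\qquad\|g_t-u_{t+1}\|=O(e_t)\quad(t<T\text{ in the second bound}).\tag{6}$$
The function $e_t$ and its gradient vanish at $u_t$, and its derivatives through order three are $O(1)$ nearby. By Taylor's theorem and (6), within an absolute distance of $u_t$ we have
$$e_t=\Theta(\|x_t-u_t\|^2),\qquad\langle\nabla e_t,x_t-u_t\rangle=2e_t+O(\|x_t-u_t\|^3)\ge e_t.\tag{7}$$
None of these constants depends on $\delta$.

Let $\rho$ be a $C^\infty$ nondecreasing function with $\rho(q)=q$ for $q\le2$ and $\rho$ constant for $q\ge3$. Let $\zeta:\mathcal H\to\mathcal H$ be a $C^\infty$ radial map that is the identity on the ball of radius $3$. Choose it $1$-Lipschitz and bounded by $4$, with first three derivatives $O(1)$. Define
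$$F^\circ(x)=\sum_{t=1}^T\Big[\tfrac12\|x_t\|^2+\rho\Big(\frac{e_t}{\delta^2}\Big)-\chi\Big(\frac{e_{t-1}}{\delta^2}-1\Big)\big(8+\langle g_{t-1},\zeta(x_t)\rangle\big)\Big].\tag{8}$$
For small $\delta$, (6) gives $\|g_{t-1}\|\le2$ wherever $e_{t-1}\le2\delta^2$. The last factor in (8) then lies in $[0,16]$.

**Lemma 12.** For a small absolute $\delta$, $\|\nabla F^\circ(x)\|\le\delta^2$ implies $e_T\le\delta^2$.

*Proof.* Suppose not, and let $t\ge1$ be the first index with $e_t>\delta^2$. The gate in summand $t$ equals $1$, and $g_{t-1}=u_t+O(\delta^2)$. We examine the gradient in $x_t$.

If $e_t\le2\delta^2$, this gradient is $(1+\lambda)\delta^{-2}\nabla e_t+O(1)$ for some $\lambda\ge0$. By (7), its norm is $\Omega(1/\delta)-O(1)>\delta^2$.

If $e_t>2\delta^2$, summand $t+1$ is locally independent of $x_t$. The gradient is then
$$x_t-D\zeta(x_t)^\top g_{t-1}+\delta^{-2}\rho'(e_t/\delta^2)\nabla e_t .$$
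If also $e_t\le3\delta^2$, then $D\zeta(x_t)=I$. By (7), the component of the gradient along $x_t-u_t$ is at least $\|x_t-u_t\|-O(\delta^2)=\Omega(\delta)>\delta^2$.

If $e_t>3\delta^2$, the last term vanishes. A gradient of norm at most $\delta^2$ forces $\|x_t\|\le3$, and hence $x_t=u_t+O(\delta^2)$. Then $e_t=O(\delta^4)$ by (7). Every case gives a contradiction. ∎

From now on $\delta$ is fixed. The gap of $F^\circ$ is $O(T)$. Each summand of (8) involves two adjacent blocks and has $O(1)$ second and third derivatives. So the second and third derivatives of $F^\circ$ are $O(1)$.

### 6.4 The losses

Estimating each $v_t$ by $s^2\Pi v_t$ could give variance of order $Ts^2$. To avoid this, we use the last accurate stage as a control variate for all the others.

Put $a_0=1$. Define
$$a_j=\chi\Big(\frac{e_j+\langle v_j,Zv_j\rangle}{\delta^2}-4\Big)\quad(j\ge1),\qquad\omega_j=a_j\prod_{i>j}(1-a_i),\qquad r=\sum_{j=0}^T\omega_j2^{-j}v_j .$$
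The weights $\omega_j$ sum to $1$. The loss $f_Z$ is formula (8), with $v_t$ inside $g_t$ replaced by $\hat v_t$, and $e_t$ replaced by $\hat e_t$, where
$$\hat v_t=v_t+2^tZr,\qquad\hat e_t=e_t+\langle2v_t-2^tr,\;2^tZr\rangle .$$

**The loss depends only on $(\Pi,\Pi\theta)$.** This pair determines every $\Pi v_j$. It determines the weights, because $\|v_j\|^2+\langle v_j,Zv_j\rangle=s^2\|\Pi v_j\|^2$. Hence it determines $\Pi r$ and $\theta-r=\sum_j\omega_j2^{-j}w_j$.

It therefore determines $c_t:=v_t-2^tr=2^t(\theta-r)-w_t$. Finally,
$$\hat v_t=c_t+2^ts^2\Pi r,\qquad\hat e_t=\|x_t-\phi(w_t)\|^2+\|c_t\|^2+2^ts^2\langle2c_t+2^t\Pi r,\Pi r\rangle .$$

**Lemma 13.** We can write $f_Z=F^\circ+\mathcal L_Z+\mathcal R_Z$, where $\mathcal L_Z$ is linear in $Z$. The following bounds hold uniformly in $\theta$, $x$ and unit vectors $h$.

(a) Each of $\mathcal R_Z$, $\nabla\mathcal R_Z$, $\nabla^2\mathcal R_Zh$ and $D^3\mathcal R_Z[h,h,h]$ has mean square $o(1)$.

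(b) Both $\nabla\mathcal L_Z$ and $\nabla^2\mathcal L_Zh$ have mean square $O(s^2)$.

*Proof.* Consider the vector fields $v_0,\dots,v_T$ and $D\phi(2w_{t-1})^\top\zeta(x_t)$ for $1\le t\le T$. They do not depend on $Z$, and they and their first three derivatives are $O_T(1)$. Let $S(x)$ list the numbers $\langle a(x),Zb(x)\rangle$ over all pairs $a,b$ of these fields.

By construction,
$$f_Z(x)=\tfrac12\|x\|^2+\Psi(x,S(x)),$$
where $\Psi$ does not depend on $Z$, and setting $S=0$ gives $F^\circ$.

On the bounded range of $S$, the derivatives of $\Psi$ of order at most three in $x$, and of any fixed order in $S$, are $O_{T,s}(1)$. Indeed, the only unbounded ingredients are the terms $\|x_t-\phi(w_t)\|^2$. These occur only inside functions that are constant for large arguments.

Let $\mathcal L_Z=\partial_S\Psi(x,0)\cdot S(x)$. Taylor's theorem gives
$$\mathcal R_Z=\sum_{p,q}\Psi_{pq}(x,S(x))\,S_p(x)\,S_q(x),$$
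where the coefficients $\Psi_{pq}$ obey the same derivative bounds.

(a) Expand the listed derivatives by the product rule. In every term, at least one of $S_p,S_q$ is differentiated only in the fixed direction $h$, or not at all. That factor is a sum of $O(1)$ expressions $\langle a,Zb\rangle$, with $a,b$ nonrandom and of norm $O_T(1)$. By Lemma 10(a), it has mean square $O_{T,s}(1/D)$. All other factors are $O_{T,s}(1)$.

(b) In $\hat v_t-v_t$ and $\hat e_t-e_t$, the weights $\omega_j$ always multiply a term containing $Z$. To first order, we may therefore evaluate $a_j$, $\omega_j$ and $r$ at $Z=0$. We do so for the rest of the proof. Then
$$\mathcal L_Z=\langle b,Zr\rangle,\qquad b=\sum_{t=0}^T2^tb_t,\qquad b_t=\frac{\partial F^\circ}{\partial e_t}\,(2v_t-2^tr)+\frac{\partial F^\circ}{\partial v_t},$$
where the partial derivatives treat $e_t$ and $v_t$ as independent arguments of (8). The field $b_t$ vanishes wherever $e_t>3\delta^2$.

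Fix $x$, and let $t_*\ge0$ be the last index with $e_{t_*}\le3\delta^2$. Near $x$ we have $b_t=0$ for $t>t_*$. We also have $a_{t_*}=1$ there, so $\omega_j=0$ for $j<t_*$.

We claim that every $\omega_j$ has $O(1)$ first and second derivatives. Each $a_i$ depends only on $x_i$, has $O(1)$ first and second derivatives, and satisfies $\|\nabla a_i\|^2=O(a_i)$. Put $\bar a=\sum_{i>j}a_i$. Then $\sum_{i>j}|Da_i[h]|=O(\sqrt{\bar a})$ and $\sum_{i>j}|D^2a_i[h,h]|=O(1)$.

The product $\prod_{i>j}(1-a_i)$, with at most two factors omitted, is at most $e^{2-\bar a}$. So its first two derivatives are $O((1+\bar a)e^{-\bar a})=O(1)$. This proves the claim.

On the support of $a_j$, the field $v_j$ and its first two derivatives are $O(1)$. Summing a geometric series shows that $r$ and its first two derivatives are $O(2^{-t_*})$ at $x$. It follows that each $b_t$ and its first two derivatives are $O(1)$. Hence $b$ and its first two derivatives are $O(2^{t_*})$.

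Both $\nabla\mathcal L_Z$ and $\nabla^2\mathcal L_Zh$ are therefore sums of at most four terms $MZa$. In each term, the operator $M$ and the vector $a$ are nonrandom, with $\|M\|\|a\|=O(1)$. Now apply (5). ∎

Since $\mathbb E\mathcal L_Z=0$, Lemma 13(a) shows that $F-F^\circ$ and its first three derivatives are uniformly $o(1)$. For large $D$, the function $F$ thus has gap $O(T)$, is $O(1)$-smooth, and has an $O(1)$-Lipschitz Hessian.

Lemma 13 also gives variance $O(s^2)$ and $\mathbb E\|\nabla^2f_Z(x)h\|^2=O(s^2)$. Integrating the latter along segments gives mean-square smoothness $O(s)$.

Finally, for large $D$, the condition $\|\nabla F(\hat x)\|\le\delta^2/2$ implies $e_T\le\delta^2$ by Lemma 12. Then $2^{-T}w(\hat x_T)$ is within $2^{-T}\delta$ of $\theta$. By Lemma 10(b), this has probability at most $1/4$ when $n<Ts^2/8$. Proposition B follows. ∎
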